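\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Small energy blow up for the wave CMC equation]{Blow up at Arbitrarily Small Energy for the Wave Constant Mean Curvature equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper concerns the wave constant mean curvature (CMC) equation
\begin{equation} \label{eq:CMC}
-\partial_t^2 u + \Delta u = 2 u_x \wedge u_y, \qquad u \colon [0,T) \times \R^2 \to \R^3 .
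\end{equation}
We write $z=x+iy$ and $\partial u=(u_t,\nabla u)$, and $\|\cdot\|$ is the norm of $L^2(\R^2)$. The conserved energy
$$
E(u,u_t)=\int_{\R^2} \frac12 |\partial u|^2+\frac23\, u\cdot (u_x\wedge u_y)
$$
is invariant under scaling. By Brezis-Coron \cite{BC}, the non-constant stationary solution of least energy is, up to symmetries,
$$
W(z)=\frac{(2x,\,2y,\,|z|^2-1)}{1+|z|^2}, \qquad \|\nabla W\|^2=8\pi, \quad E(W,0)=\frac{4\pi}{3}.
$$

Chanillo-Yung \cite{CY1} showed that smooth compactly supported data with $E(u_0,u_1)<E(W,0)$ and $\|\nabla u_0\|>\|\nabla W\|$ lead to blow up in finite time. This is one half of the dichotomy that Kenig-Merle \cite{KM} established for the focusing energy critical wave equation. The other half would say that the solution is global whenever
\begin{equation} \label{eq:below}
E(u_0,u_1)<E(W,0) \quad \text{and} \quad \|\nabla u_0\|<\|\nabla W\|.
\end{equation}
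In \cite{CY2} Chanillo and Yung set the goal of carrying out the Kenig-Merle method for (\ref{eq:CMC}), and as a first step they excluded self-similar blow up. For wave maps in $2+1$ dimensions, global regularity holds at small energy by Tao \cite{Tao} and Tataru \cite{Tat}, and below the ground state by Sterbenz-Tataru \cite{ST}. For the null form in (\ref{eq:CMC}), Zhou \cite{Z} proved local well-posedness in $H^s$ for $s>5/4$, and showed that iteration fails for smaller $s$. Grigoryan-Nahmod \cite{GN} came arbitrarily close to scaling in Fourier-Lebesgue spaces, and random data of finite energy were considered in \cite{CCMNS}. None of these results decides whether a smooth solution of small energy stays smooth.

Our main theorem is that it need not.

\begin{thm} \label{thm:main}
For every $\varepsilon>0$ there are $T<\infty$ and a smooth solution $u$ of (\ref{eq:CMC}) on $[0,T)\times\R^2$, with initial data in $C_c^\infty$, such that
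$$
\sup_{0\le t<T}\|\partial u(t)\|<\varepsilon \qquad \text{and} \qquad \lim_{t\to T^-}\|\nabla u(t)\|_{L^\infty}=\infty .
$$
Furthermore, $(u,u_t)$ has no limit in $\dot H^1\times L^2$ as $t\to T^-$.
\end{thm}

For small $\varepsilon$ these data satisfy (\ref{eq:below}), by Wente's inequality. So the global half of the Kenig-Merle dichotomy is false for (\ref{eq:CMC}), and no lowering of the threshold repairs it.

The reason is that (\ref{eq:CMC}) is not Lorentz invariant. For $0<v<1$ and $\gamma=(1-v^2)^{-1/2}$, the function $\gamma^{-1}W(\gamma(x+vt)+iy)$ is a travelling wave with $\|\partial u\|^2=8\pi/\gamma$. Fast bubbles therefore have small energy. We let four of them shrink and collide. The precise statement is more convenient with time reversed, so that the singularity is at $t=0$.

\begin{thm} \label{thm:profile}
There are speeds $v<1$ arbitrarily close to $1$ for which the following holds. For some $\nu,T>0$, equation (\ref{eq:CMC}) has a smooth solution $u$ on $(0,T]\times\R^2$, supported in a fixed disc, with $\|\partial u(t)\|^2\le 33\pi/\gamma$, such that
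$$
\partial u(t)-\sum_{j=1}^4 (v\partial_x,\partial_x,\partial_y)\left[\frac1\gamma R_j(t)\, W\left(\frac{\gamma(x+vt)+iy-b_j(t)}{\lambda_j(t)}\right)\right]
$$
converges in $L^2$ as $t\to0^+$. Here $R_j(t)\in SO(3)$, and
$$
\lambda_j\simeq t^{1+2\nu}, \qquad |b_j|\lesssim t^{1+\nu}, \qquad |b_j-b_k|\simeq t^{1+\nu}\quad (j\ne k).
$$
\end{thm}

Since a fixed amount of energy concentrates at a point, Theorem~\ref{thm:main} follows on replacing $t$ by $T-t$. We make no claim about the stability of these solutions.

Next we describe the motion of the bubbles. In their common rest frame, the $j$-th bubble has a center $a_j\in\C$, and its size and orientation are encoded in a vector $\zeta_j=(\zeta_j^+,\zeta_j^-)\in\C^2\setminus\{0\}$. Put $[\zeta,\tilde\zeta]=\zeta^+\tilde\zeta^--\zeta^-\tilde\zeta^+$ and $\kappa=v^{-2}-1$. We will find that to leading order
\begin{equation} \label{eq:ODE}
\ddot a_j-\kappa\,\ddot{\bar a}_j=2\sum_{k\ne j}\frac{[\zeta_j,\zeta_k]^2}{(a_j-a_k)^3}, \qquad
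\dot\zeta_j=\sum_{k\neq j}\frac{[\zeta_j,\zeta_k]\,\zeta_k}{(a_j-a_k)^2}.
\end{equation}
For $\kappa=0$ this is a complex form of the integrable Euler-Calogero-Moser system of Gibbons-Hermsen \cite{GH} and Wojciechowski \cite{Woj}. This reflects the fact that the rest frame equation becomes, at $v=1$, the integrable pseudodual chiral model, whose lumps were studied by Dimakis and M\"uller-Hoissen \cite{DM}. For blow up we need a collapse in which the relative speeds tend to zero. The small non-integrable term provides one.

\begin{thm} \label{thm:ODE}
There are arbitrarily small $\kappa>0$ for which (\ref{eq:ODE}) has a four-body solution on $0<t<\infty$, with distinct $a_j$ and non-zero $\zeta_j$, such that
$$
a_j(kt)=k^{1+\nu}a_j(t), \qquad \zeta_j(kt)=k^{\frac12+\nu}\zeta_j(t)
$$
for some $k>1$ and $\nu>0$.
\end{thm}

The solution consists of two tight pairs which undergo infinitely many near collisions. After an inversion of time it escapes to infinity in finite time, in the spirit of the singularities of Mather-McGehee \cite{MM} and Xia \cite{X} in celestial mechanics.

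To pass from Theorem~\ref{thm:ODE} to Theorem~\ref{thm:profile}, we build an approximate solution to high order and then solve for the error starting from the singular time. This strategy goes back to Krieger-Schlag-Tataru \cite{KST}. See Kadar \cite{Ka} for a version that produces smooth solutions, and \cite{Coll} for colliding solitons of the focusing wave equation. Our energy functional combines a localized momentum, as in Martel-Merle \cite{MaMe}, with a virial correction, as in Rapha\"el-Rodnianski \cite{RR} and Jendrej \cite{J}. The negative direction of each bubble is controlled by its momentum, as in Grillakis-Shatah-Strauss \cite{GSS}.

\section{Preliminaries}

We collect here four tools. For functions defined for small $t>0$, we write $f\preceq g$ if $|f|\le C_\delta t^{-\delta}g$ for every $\delta>0$.

Let $Q=W-e_3$, which vanishes at infinity. The linearization of the stationary equation at $Q$ is
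$$
L=-\Delta+V,\qquad V\psi=2(Q_x\wedge\psi_y+\psi_x\wedge Q_y).
$$
It is symmetric, and $LQ=\Delta Q$. It annihilates the six dimensional space $\cK$ spanned by $Q_x$, $Q_y$, $z\cdot\nabla Q$ and $\Omega\wedge Q$, $\Omega\in\R^3$. The next result is Lemma 5.5 of \cite{I} and Proposition 4.1 of \cite{CM}.

\begin{prop}[Isobe, Chanillo-Malchiodi] \label{prop:CM}
There is $c>0$ such that $\langle L\psi,\psi\rangle\ge c\|\nabla\psi\|^2$ whenever $\psi$ is orthogonal in $\dot H^1$ to $Q$ and to $\cK$. The solutions of $L\psi=0$ with $\nabla\psi\in L^2$ are the elements of $\cK+\R^3$.
\end{prop}

From this we get a right inverse for $L$.

\begin{prop} \label{prop:G}
There is a linear operator $G$ with the following property. If $|\nabla^lf|\le C_l\langle z\rangle^{-2-l}$ for all $l$, and $f$ is orthogonal to $\cK$ in $L^2$, then $LGf=f$ and $|\nabla^lGf|\lesssim\langle z\rangle^{\delta-l}$ for all $l$ and $\delta>0$. Each of these bounds involves finitely many $C_l$.
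\end{prop}

\begin{proof}
Let $H^k_\delta$ have the norm $\sum_{l\le k}\|\langle z\rangle^{l-\delta-1}\nabla^l\psi\|$. For $0<\delta<1$, the map $\Delta\colon H^{k+2}_\delta\to H^k_{\delta-2}$ is onto and its kernel consists of the constants \cite{McO}. Since $V$ is compact between these spaces, $L$ has index $3$. If $L\psi=0$, then $\Delta\psi$ is $O(|z|^{\delta-3})$ and is the divergence of a field of size $O(|z|^{\delta-2})$, so $\nabla\psi\in L^2$. Thus the kernel has dimension $9$. The range then has codimension $6$, and equals $\cK^\perp$. Normalizing $Gf$ by nine fixed compactly supported linear conditions makes it independent of $k$ and $\delta$.
\end{proof}

Next we solve the wave equation near the tip of a cone, without creating a singularity on the light cone.

\begin{prop} \label{prop:wave}
Let $\beta\in\R$ and $\nu>0$. Suppose $g$ is supported in $t^{1+\nu}\le|z|\le5t$ and $|z|^l\nabla^l(t\partial_t)^ig\preceq t^{\beta-2}$ for all $i,l$. Then for small $t>0$ there is a smooth solution of $\psi_{tt}-\Delta\psi=g$ such that, on $|z|\le5t$ and for all $i,l$,
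$$
(t\partial_t)^i\psi\preceq t^\beta,\qquad (t^{1+\nu}+|z|)^l\,\nabla^{l+1}(t\partial_t)^i\psi\preceq t^{\beta-1}.
$$
\end{prop}

\begin{proof}
Split $g=\sum g_k$, with $g_k$ supported where $\frac12\le2^kt\le2$. Let $\psi_k$ be the solution with source $g_k$ which vanishes for $2^kt\ge2$, and rescale by $2^k$. On bounded sets, the energy inequality bounds every $\partial_t^i\psi_k$ in $H^1$ by $C_\delta2^{-k(\beta-\delta)}$. Elliptic estimates for $\Delta\psi_k=\partial_t^2\psi_k-g_k$ give the same bound in $C^1$, and for all derivatives where $2^kt<\frac14$.

Let $n$ be the least integer $\ge\max(\beta,0)$. Subtract from $\psi_k$ its Taylor polynomial of degree less than $n$ at the origin, which is a free wave. On $|z|\le6t$ the difference is at most $C_\delta2^{-k(\beta-\delta)}(2^kt)^n$ if $2^kt\le2$. If $2^kt\geq2$ it is at most $C_\delta2^{-k(\beta-\delta)}(2^kt)^{n-1}$, and it is zero when $n=0$. The same holds after applying $(t\partial_t)^i$ or $t\nabla(t\partial_t)^i$. Summing over $k$ proves the claim for $l=0$. Interior elliptic estimates on discs of radius comparable to $t^{1+\nu}+|z|$ give the rest.
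\end{proof}

Finally, we use the Poincar\'e-Miranda theorem in a form that allows equations to be imposed one after another.

\begin{prop}[Poincar\'e-Miranda] \label{prop:PM}
Let $\mathcal R_0$ be a compact box in $\R^n$. For $i=1,\dots,n$, let $F_i$ be a continuous real function on $\mathcal R_{i-1}$, and let $\mathcal R_i$ be its zero set. Suppose that $F_i$ is positive where $\mathcal R_{i-1}$ meets one of the two faces normal to the $i$-th axis, and negative where it meets the other. Then $\mathcal R_n\neq\emptyset$.
\end{prop}

This reduces to the classical statement by Tietze's theorem: extend $F_i$ first to the two faces, keeping its signs, and then to $\mathcal R_0$.

\section{The four-body equations}

In this section we prove Theorem~\ref{thm:ODE}. The notation introduced here is not used afterwards.

\subsection{Two tight pairs}

Lengths and times can be rescaled separately in (\ref{eq:ODE}), by $(a,\zeta)\mapsto(ra,r\zeta)$ and $(a,\zeta)\mapsto(a(kt),k^{1/2}\zeta(kt))$. The flow preserves the conditions
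$$
a_{j+2}=-a_j,\quad \zeta_{j+2}=(i\zeta_j^+,-i\zeta_j^-)\quad(j=1,2),\qquad \zeta_1^+\zeta_1^-+\zeta_2^+\zeta_2^-=0,
$$
which we now impose. Put
$$
x=a_1-a_2,\quad X=a_1+a_2,\quad \sigma_j=[\zeta_1,\zeta_{j+1}],\quad I=\tfrac12\left((X+x)^{-2}+(X-x)^{-2}\right).
$$
Then $\sigma_1^2+\sigma_2^2+\sigma_3^2=0$, and (\ref{eq:ODE}) gives the closed system
\begin{equation} \label{eq:red}
\begin{gathered}
\ddot x-\kappa\ddot{\bar x}=4\sigma_1^2x^{-3}-2\sigma_2^2\,\partial_xI,\qquad
\ddot X-\kappa\ddot{\bar X}=4\sigma_3^2X^{-3}-2\sigma_2^2\,\partial_XI,\\
\dot\sigma_1=2\sigma_2\sigma_3(X^{-2}-I),\quad \dot\sigma_2=2\sigma_3\sigma_1(x^{-2}-X^{-2}),\quad \dot\sigma_3=2\sigma_1\sigma_2(I-x^{-2}).
\end{gathered}
\end{equation}
We work where $|x|\ll|X|$ and $|\sigma_1|\ll|\sigma_2|$, on the branch $\sigma_3\approx-i\sigma_2$. There the four products $\zeta_j^+\zeta_k^-$, $j,k\in\{1,2\}$, are non-zero and are determined by $\sigma$. So $\zeta$ is recovered, up to an overall sign, from $\sigma$ and the equation
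\begin{equation} \label{eq:ratio}
\frac{d}{dt}\log\frac{\zeta_1^+}{\zeta_2^-}=-\frac{4i\,\sigma_2\,xX}{(X^2-x^2)^2}.
\end{equation}

Let $h>0$ be small and $|X_0|=1$. Define $b,Y,A,C,S$ by
$$
x=hb,\qquad X=X_0+h^2Y,\qquad A=\frac{2\sigma_2b}{X^2},\qquad C=\frac{X^2b}{2\sigma_2},\qquad 4i\sigma_1=h^2S,
$$
so that $AC=b^2$. Up to errors $O(h^2)$, locally uniformly where $AC\neq0$, system (\ref{eq:red}) reads
$$
A\dot C-\dot AC=S,\qquad \dot S=-6A^2,\qquad \frac{\ddot b-\kappa\ddot{\bar b}}{b}=f:=-\frac{S^2}{4(AC)^2}-\frac{3A}{C},
$$
together with
\begin{equation} \label{eq:Y}
\ddot Y-\kappa\ddot{\bar Y}=6A^2/X_0 .
\end{equation}
We use $A,C,Y$ and their time derivatives as coordinates. For $h=0$ the equations for $A$ and $C$ become
\begin{equation} \label{eq:M}
\ddot A=\mu A,\qquad \ddot C=\mu C-6A,\qquad \mu=\kappa\frac{\ddot{\bar b}}{b}=\kappa\frac{|AC|}{AC}\,\overline{(\mu+f)}.
\end{equation}
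The last relation determines $\mu$, and $|\mu|\lesssim\kappa|f|$. System (\ref{eq:M}) is invariant under complex conjugation, under multiplication of $(A,C)$ by a non-zero real number, and under $(A,C)\mapsto(kA(kt),k^{-1}C(kt))$. Differentiation shows that
$$
E=\re(\dot A\dot C+3A^2)-\kappa|\dot b|^2,\qquad K=\re(3\dot AC-A\dot C)-\kappa\frac{d}{dt}|b|^2
$$
satisfy
\begin{equation} \label{eq:EK}
\dot E=0,\qquad \dot K=2E.
\end{equation}

\subsection{One near collision}

Describe a state of (\ref{eq:M}) by four complex numbers $a,c,\tau,g$, through
$$
A=a\tau,\qquad \dot A=a,\qquad C=c\tau-a\tau^3+g,\qquad \dot C=c-3a\tau^2 .
$$
When $\kappa=0$, the numbers $a,c,g$ are constant and $\dot\tau=1$. We use the scale invariant section $\re\tau=\frac12|c/a|^{1/2}$. Rescaling time leaves $c$ unchanged, and the two scalings let us \emph{normalize} a state so that $|a|=|c|=1$.

Let $\delta>0$ be small, and let $\kappa$ be small in terms of $\delta$. For a normalized state on the section put
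$$
c=e^{i(\pi/4+\vartheta)},\qquad w=\left(\delta^{-2}\im\tau,\ \delta^{-2}\im(ag),\ \kappa^{-2}E,\ \kappa^{-2}K\right).
$$
We have $E=\re(ac)+O(\kappa)$ and $K=\re(2ac\tau+3ag)+O(\kappa)$. Hence $(\vartheta,w)$ are coordinates on a fixed neighborhood of the state $a=c=e^{i\pi/4}$, $\tau=\frac12$, $g=0$. We start the solution at $t=\frac12$, with $|\vartheta|\le\delta$ and $w\in[-1,1]^4$. Implied constants below do not depend on $\delta$ or $\kappa$.

\begin{lem} \label{lem:bounce}
There is a continuous real function $m(\kappa,\vartheta,w)=\vartheta+O(\delta^2)$ with the following property. Suppose $m=-e^{-4l/\kappa}$, with $\frac12\le\kappa l\le7$. Then the solution of (\ref{eq:M}) stays in $AC\ne0$ up to a later transversal crossing of the section, which depends continuously on the parameters. The values $a',c'$ at this crossing satisfy the following.
\begin{enumerate}
\item[(a)] $\overline{c'}=2i\,e^{i\pi/4}\exp\left(il-\frac14\kappa l+O(\delta)\right)$.
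\item[(b)] The conjugate of the final state, once normalized, has $ac=i+O(\delta)$ and $w\in[-\frac12,\frac12]^4$.
\item[(c)] We have $A=e^{i\pi/4}t+O(\delta)$ up to a time $1-O(\delta)$, and then $A=O(1)$ up to a time $t_*=1+O(\delta)$. Afterwards $A=a'(t-t_*)(1+O(\delta))+O(1)$. The new unit of time $|c'/a'|^{1/2}$ tends to $0$ with $\kappa$.
\end{enumerate}
\end{lem}

The sign of the term $-\frac14\kappa l$ is the essential point. It allows a deep near collision to undo the factor $2$ in (a).

\begin{proof}
\emph{Step 1: definition of $m$.} Put
$$
T=-\frac{AC}{S}=|T|e^{i\theta},\qquad -S=|S|e^{i\phi},\qquad p=\frac{T\dot A}{A},\qquad q=-\frac{6T^2A}{C}.
$$
Let $ds=dt/|T|$. Then (\ref{eq:M}) becomes
\begin{equation} \label{eq:ric}
\begin{aligned}
T_s&=e^{-i\theta}(2p-1+q)\,T, &\qquad p_s&=e^{-i\theta}(p^2-p+pq+\mu T^2),\\
S_s&=-e^{-i\theta}q\,S, & q_s&=e^{-i\theta}(4p-1+2q)\,q,
\end{aligned}
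\end{equation}
where $\mu T^2=O(\kappa)$ is the smooth function of $(\theta,\phi,q)$ given by
\begin{equation} \label{eq:muT}
\mu T^2=\kappa e^{i(3\theta-\phi)}\,\overline{\left(\mu T^2-\tfrac14+\tfrac12q\right)}.
\end{equation}
When $\kappa=0$, $ac=i$, $g=0$ and $\tau=t$, one finds $T=(e^{2i\vartheta}-t^2)/2t$, $p=T/t$ and $q=-3p$. Fix a small absolute constant $\theta_0$, and then a large one $C_0$. Put $s=0$ at $t=1-C_0\delta$. By continuous dependence, at this time
$$
|\theta|<\theta_0,\quad \im T=\vartheta+O(\delta^2),\quad |p|+|q|+|A-e^{i\pi/4}|+|S+2i|=O(\delta).
$$
While $|\theta|\le\pi/2$, both $p$ and $q$ remain $O(\delta)$. Indeed they are damped when $|\theta|\le\theta_0$, and the range $\theta_0\le|\theta|\le\pi/2$ is crossed in bounded time $s$, because $\theta_s=\sin\theta+O(\delta)$. Thus $\dot T=-1+O(\delta)$, and $\re T$ reaches $0$ at a time $t_*=1+O(\delta)$. Let $m=\lim_{t\to t_*}\im T$; it is zero if a collision occurs. The estimate for $\dot T$ shows that $m$ is continuous and equals $\vartheta+O(\delta^2)$.

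\emph{Step 2: the fall.} From now on $m=-\epsilon$, where $\epsilon=e^{-4l/\kappa}$. Let $s_1$ be the first time at which $|\theta|=\theta_0$. Then $|T(s_1)|\simeq\epsilon$, so $s_1\simeq\kappa^{-2}$. On $[0,s_1]$ we have $S=-2i+O(\delta)$ and $|q|+|\phi-\phi(s_1)|\lesssim\delta e^{-s/2}$.

For $q=0$ and $\phi=\phi(s_1)$, the equations for $(\theta,p)$ have a rest point $(\theta_*,p_*)=O(\kappa)$, by the implicit function theorem. The deviations $\tilde\theta=\theta-\theta_*$ and $\tilde p=p-p_*$ obey
$$
|\tilde\theta|_s\ge\tfrac34|\tilde\theta|-O(|\tilde p|+\delta e^{-s/2}),\qquad
|\tilde p|_s\le-\tfrac34|\tilde p|+O(\kappa|\tilde\theta|+\delta e^{-s/2}).
$$
Integrating the first backwards from $s_1$, and the second forwards from $0$, gives
\begin{equation} \label{eq:saddle}
|\tilde\theta|\lesssim\delta e^{-s/2}+e^{(s-s_1)/2},\qquad |\tilde p|\lesssim\delta e^{-s/2}+\kappa e^{(s-s_1)/2}.
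\end{equation}
At the rest point, $\theta_*=\arg(1-2p_*)$ and $\mu T^2-\frac14=-\frac14(1-2p_*)^2$. With $\psi=\phi(s_1)+\theta_*$, equation (\ref{eq:muT}) then gives
$$
(1-2p_*)^{-2}=1-\kappa e^{-i\psi}.
$$

We determine $\psi$ from (\ref{eq:EK}), which shows that $K=O(\kappa^2)$ throughout. In the present variables,
$$
K=|S|\re\left(e^{i\phi}(1+2p)+\kappa e^{-i\theta}(1-2p)\right).
$$
At the rest point this equals
$$
|S|\,|1-2p_*|\left(\re\left[e^{i\psi}\left(2\sqrt{1-\kappa e^{-i\psi}}-1\right)\right]+\kappa\right)=|S|\,|1-2p_*|\left(\cos\psi+O(\kappa^2)\right).
$$
At $s=s_1/2$ the solution is exponentially close to the rest point. Hence $\cos\psi=O(\kappa^2)$, and $e^{i\psi}=i+O(\kappa^2)$. It follows that
$$
\Lambda:=\frac{p_*}{1-2p_*}=\frac{\sqrt{1+i\kappa}-1}{2}+O(\kappa^3)=\frac{i\kappa}{4}+\frac{\kappa^2}{16}+O(\kappa^3).
$$
The $s$-derivative of $\log A+\Lambda\log|T|$ is $e^{-i\theta}p+\Lambda\re\left(e^{-i\theta}(2p-1+q)\right)$. It vanishes at the rest point, so it is $O(|\tilde p|+\kappa|\tilde\theta|+|q|)$. By (\ref{eq:saddle}) its integral is $O(\delta)$. Thus $A$ stays bounded, and
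\begin{equation} \label{eq:A1}
A(s_1)=e^{i\pi/4}\exp\left(il+\tfrac14\kappa l+O(\delta)\right).
\end{equation}

\emph{Step 3: the turn.} Put $t=t_*+\epsilon r$ and $R=\delta^{-3}$. Here $o(1)$ refers to $\kappa\to0$ with $\delta$ fixed. For $|r|\le R$, the difference $s-s_1$ is bounded in terms of $R$. So on this interval $q$ is exponentially small, $p/\kappa$ is bounded in terms of $R$, and $T/\epsilon=-r-i+o(1)$. By (\ref{eq:muT}),
$$
\left(\frac{A_r}{A}\right)_r=\epsilon^2\mu+o(\kappa)=\frac\kappa4e^{-i\phi}\frac{r+i}{(1+r^2)^{3/2}}+o(\kappa),\qquad e^{i\phi}=i+o(1).
$$
At $r=-R$ we have $A_r/A=O(\kappa/R)$, by (\ref{eq:saddle}). So at $r=R$,
$$
\frac{A_r}{A}=\frac\kappa2\left(1+O(R^{-1})\right),\qquad \frac{C}{C_r}=R+i+o(1).
$$
Let $A_0$ and $c_0$ be the values of $A$ and $\dot C$ at $r=R$. Then $A_0$ satisfies (\ref{eq:A1}), and $A_0c_0=S(1-p)=-2i+O(\delta)$.

\emph{Step 4: the escape.} Write $A=A_0\hat A$ and $C=\epsilon c_0\hat C$. Put $\hat\mu=\epsilon^2\mu$, $\omega=\epsilon A_0/c_0$ and $r_1^2=2/(\kappa\omega)$. Then
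$$
\hat A_{rr}=\hat\mu\hat A,\qquad \hat C_{rr}=\hat\mu\hat C-6\omega\hat A .
$$
Consider $R\le r\le0.6|r_1|$, under the bootstrap assumptions $|\hat A|\simeq1+\kappa r$ and $|\hat C|\simeq r$. The Wronskian of $\hat A$ and $\hat C$ is then $O(1+|\omega|r(1+\kappa r)^2)$. Therefore
$$
|\hat\mu|\lesssim\frac{\kappa}{r^2(1+\kappa r)^2}+\frac{\kappa|\omega|(1+\kappa r)}{r},\qquad
\int|\hat\mu\hat A|\,dr\lesssim\frac\kappa R,\qquad \int|\hat\mu\hat C|\,dr\lesssim\kappa\log\frac1\kappa .
$$
This gives $\hat A_r=\frac\kappa2(1+O(R^{-1}))$ and $\hat C_r=1-3r^2/r_1^2+O(R^{-1})$, which closes the bootstrap.

For $0.4\le r/|r_1|\le0.6$ we conclude that $g=O(\epsilon r/R)$, and that up to factors $1+O(R^{-1})$,
$$
a=\frac{\kappa A_0}{2\epsilon},\qquad c=c_0,\qquad \tau=\epsilon r,\qquad |c/a|^{1/2}=\epsilon|r_1|\simeq(\epsilon/\kappa)^{1/2}.
$$
Since $\mu\tau^2=O(\kappa)$ in this range, the section is crossed there exactly once, and transversally. Claims (a) and (c) follow, and so does the value of $ac$ in (b). The first two components of $w$ are $O(\delta^{-2}/R)=O(\delta)$. The last two tend to $0$ with $\kappa$, because $E,K=O(\kappa^2)$ and normalization multiplies them by positive powers of the new unit of time.
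\end{proof}

\subsection{Closing the orbit}

\begin{proof}[Proof of Theorem~\ref{thm:ODE}]
Fix a small $\delta$, then a large $N\in\frac\pi2+2\pi\mathbb Z$, and then a small $h$. We join two near collisions of different depths. The unknowns are
\begin{gather*}
\vartheta_1,\vartheta_2\in[-\delta,\delta],\qquad w_1,w_2\in[-1,1]^4,\qquad l_1-3N,\ l_2-N,\ \varrho\in[-1,1],\\
\kappa N\in[1,2],\qquad y\in[-1,1]^2\subset\C,\qquad \alpha\in[0,\pi/2].
\end{gather*}
Let $X_0=e^{i\alpha}$. The first leg starts from the normalized state $(\vartheta_1,w_1)$, with $Y=0$ and $\dot Y=y$. The second leg starts from $e^\varrho$ times the conjugate of the normalized state $(\vartheta_2,w_2)$. It takes $Y$ and $\dot Y$ from the end of the first leg. At the end of each leg we rescale time so that $|a|=|c|$. At the end of the second we also divide lengths by $|X|=1+O(h^2)$.

We apply Proposition~\ref{prop:PM}, pairing equations with unknowns in the following order.

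(1) For $\vartheta_j$, impose $m(\kappa,\vartheta_j,w_j)=-e^{-4l_j/\kappa}$. The sign condition holds because $m=\vartheta_j+O(\delta^2)$. On the compact set so defined, both legs of (\ref{eq:M}) avoid $AC=0$ and end transversally. For small $h$ the corresponding legs of the exact system (\ref{eq:red}) are therefore defined and continuous on this set, and satisfy the conclusions of Lemma~\ref{lem:bounce}. The remaining equations refer to these exact legs.

(2) For $w_j$, require that $w_j$ be the final value of $w$ on the other leg. The sign conditions follow from (b).

(3) By (a), the final values $c'$ and $c''$ of the two legs satisfy
$$
\overline{c'}=2e^{i\pi/4}e^{i(l_1-3N)-\frac34\kappa N+O(\delta)},\qquad -c''=2e^{\varrho}e^{i\pi/4}e^{i(l_2-N)-\frac14\kappa N+O(\delta)}.
$$
For $l_1$ and $l_2$, require that these numbers have arguments $\frac\pi4+\vartheta_2$ and $\frac\pi4+\vartheta_1$.

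(4) For $\varrho$, impose $\varrho=\log|c'|$. The right side is $\log2-\frac34\kappa N+O(\delta)$, which lies in $(-1,1)$. The second leg now continues the first.

(5) For $\kappa$, impose $\log|c''|=0$. The left side is $\log4-\kappa N+O(\delta)$, which changes sign on $1\le\kappa N\le2$. From here on $e^{2\varrho}=\frac12+O(\delta)$.

(6) For $y$, require that $y$ be the final value of $\dot Y$. By (c), the velocity acquired before a near collision is negligible in the new unit of time. So by (\ref{eq:Y}) the final value has modulus $\frac14+O(\delta)$, and lies inside the square.

(7) For $\alpha$, require that the final value of $X/X_0$ be real. To check the sign we use (c) and (6). Up to errors $O(\delta)$, from one near collision to the next we have $A=ct$ for $0\le t\le1$, and $Y$ starts at rest. So $Y$ increases by $c^2/(2X_0)$. The two values of $c^2$ are $i+O(\delta)$ and $-i/2+O(\delta)$. Hence
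$$
X/X_0=1+\tfrac14h^2\left(\sin2\alpha+i\cos2\alpha+O(\delta)\right),
$$
and the imaginary part changes sign on $[0,\pi/2]$.

Thus all the equations have a common solution, and at this solution $X/X_0>1$. After two legs the variables $(A,C,X)$ and their derivatives return to their initial values, with three changes: lengths have grown, the unit of time has shrunk, and $(A,C)$ has changed sign.

The sign change is a symmetry of the reduced system, and it reverses the right side of (\ref{eq:ratio}). So $\zeta_1^+/\zeta_2^-$ returns to its initial value after two periods. After a further multiple of the period, the signs of $x$ and $\zeta$ return as well. Continuing by the scaling symmetries, we get a solution $(\tilde a,\tilde\zeta)$ of (\ref{eq:ODE}) on $t<0$ such that
$$
\tilde a(t/k)=k^\nu\tilde a(t),\qquad \tilde\zeta(t/k)=k^{\frac12+\nu}\tilde\zeta(t),\qquad k>1,\quad \nu>0 .
$$
Finally, $a(t)=t\,\tilde a(-1/t)$ and $\zeta(t)=\tilde\zeta(-1/t)$ again solve (\ref{eq:ODE}), and have the required properties.
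\end{proof}

\section{Wave CMC equation}

Fix $\kappa<1$ and a solution $q^0=(a^0,\zeta^0)$ from Theorem~\ref{thm:ODE}. Let $v=(1+\kappa)^{-1/2}$, so that $v^2>\frac12$. Write $u_\xi=u_x+vu_t$. If
\begin{equation} \label{eq:rest}
\cP(u):=u_{tt}-\Delta u+2u_\xi\wedge u_y=0,
\end{equation}
then
\begin{equation} \label{eq:boost}
\gamma^{-1}u\left(\gamma(t+vx),\,\gamma(x+vt),\,y\right)
\end{equation}
solves (\ref{eq:CMC}). We work with (\ref{eq:rest}) until the last step. Vectors of $\R^2$ are identified with complex numbers, and the dot product on $\C^3$ is bilinear.

\subsection{Time-independent identities}

For $\zeta\in\C^2\setminus\{0\}$, define $\lambda=\frac v2|\zeta|^2$ and $R\in SO(3)$ by
$$
D(\zeta):=\frac v2\left((\zeta^+)^2-(\zeta^-)^2,\ i(\zeta^+)^2+i(\zeta^-)^2,\ -2\zeta^+\zeta^-\right)=\lambda R(e_1+ie_2).
$$
Let $Q_\zeta(z)=RQ(z/\lambda)$. Then
\begin{equation} \label{eq:D}
Q_\zeta=2\re\frac{D(\zeta)}{z}+O\left(\frac{\lambda^2}{|z|^2}\right),\qquad D(\zeta)\cdot D(\tilde\zeta)=-\frac{v^2}{2}[\zeta,\tilde\zeta]^2 .
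\end{equation}
In this subsection $Q$, $V$, $L$ and $\cK$ refer to $Q_\zeta$. We write $Q[\hat\zeta]$ and $D[\hat\zeta]$ for derivatives in $\zeta$ in the direction $\hat\zeta$. Then $\cK$ is spanned by $Q_x$, $Q_y$ and the $Q[\hat\zeta]$. Put $B\psi=2v\,\psi\wedge Q_y$, so that $BQ_x=v\Delta Q$ and $BQ_y=0$. Recall that
\begin{equation} \label{eq:ints}
\|Q_x\|^2=\|Q_y\|^2=4\pi,\qquad Q_x\cdot Q_y=0,\qquad \int Q\cdot(Q_x\wedge Q_y)=-4\pi .
\end{equation}

\begin{lem} \label{lem:static}
The second derivatives of $Q$ are orthogonal to $\cK$ in $L^2$. For $\zeta',\hat\zeta\in\C^2$ and $c\in\C^3$,
$$
\int BQ[\zeta']\cdot Q[\hat\zeta]=8\pi v^2\re[\hat\zeta,\zeta'],\qquad \int V(2\re cz)\cdot Q[\hat\zeta]=-8\pi\re\left(c\cdot D[\hat\zeta]\right).
$$
\end{lem}

\begin{proof}
The first claim holds because $\int\partial_kQ\cdot\partial_lQ$ does not depend on $\zeta$ or on the center of the bubble.

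For the second we may assume, by $SU(2)$ equivariance and scaling, that $\zeta^+>0$, $\zeta^-=0$ and $\lambda=1$. Then $Q[\zeta']=\Omega\wedge Q-\beta\,z\cdot\nabla Q$, where $2\zeta'/\zeta^+=(\beta-i\Omega_3,\,\Omega_2-i\Omega_1)$. With $f=2/(1+|z|^2)$, one computes
\begin{align*}
\left((\Omega\wedge Q)\wedge Q_y\right)\cdot(\hat\Omega\wedge Q)&=-yf^2\,(\hat\Omega\wedge\Omega)\cdot Q,\\
\left((\Omega\wedge Q)\wedge Q_y\right)\cdot(-z\cdot\nabla Q)&=xf^3(\Omega_2x-\Omega_1y).
\end{align*}
Since $\int x^2f^3=2\pi$ and $B$ is skew, the integral equals
$$
4\pi v\,(\Omega_2\hat\beta-\beta\hat\Omega_2+\Omega_3\hat\Omega_1-\Omega_1\hat\Omega_3)=8\pi v^2\re[\hat\zeta,\zeta'].
$$

As $V$ is symmetric and $LQ[\hat\zeta]=0$, the last integral equals $\int2\re(cz)\cdot\Delta Q[\hat\zeta]$. Green's formula and (\ref{eq:D}) give its value.
\end{proof}

\subsection{Approximate solutions}

Put
$$
\eta=t^\nu,\qquad d=t\eta,\qquad \ell=t\eta^2 .
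$$
The bubbles have size about $\ell$, mutual distances about $d$, and speeds at most $C\eta$. We work in the cone $|z|\le4t$, for small $t$. From here on $O(\cdot)$ is meant in the sense of $\preceq$, while $C$ denotes a true constant.

Let $\rho_j=\ell+|z-a_j^0|$ and $\rho=\min_j\rho_j$. Let $\theta_j=\theta((z-a_j^0)/d)$, where $\theta$ is a radial cutoff equal to $1$ near $0$, with support so small that the supports of the $\theta_j$ stay at distance $\gtrsim d$ from each other. Let $\mathcal D=\partial_t+\sum\theta_j\dot a_j^0\cdot\nabla$. For a weight $\omega$, write $f\in S(\omega)$ if
$$
\rho^l\nabla^l(t\mathcal D)^if\preceq\omega\qquad\text{for all } i,l .
$$
Applying $\nabla$ multiplies the weight by $1/\rho$, and applying $\partial_t$ multiplies it by $1/t+\eta/\rho$. For a curve $q'=(a',\zeta')$, write $q'\in\cQ^k$ if $a'/d$ and $\zeta'/\sqrt\ell$ lie in $S(\eta^k)$. From now on $\hat\zeta$ denotes $\sqrt\ell$ times a constant vector.

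Call $(q,\phi)$ \emph{admissible} if $q-q^0\in\cQ^1$ and $\phi\in S(\eta^2)$. For such a pair let
$$
Q_j=Q_{\zeta_j}(z-a_j),\qquad \Phi(z)=z+\sum_j\theta_j\,(a_j-a_j^0),
$$
and
\begin{equation} \label{eq:U}
U=\sum_j(1+v\re\dot a_j)\,Q_j+\phi\circ\Phi^{-1},\qquad F(q,\phi)=\cP(U)\circ\Phi .
\end{equation}
We write $V_j,L_j,B_j,\cK_j$ for the objects attached to $Q_j$, with a superscript $0$ when $q=q^0$. Since $a_j-a_j^0\in S(\ell)$, composition with $\Phi$ preserves our classes. Also $U\in S(\ell/\rho)$, and
\begin{equation} \label{eq:dU}
\partial U-\sum_j(0,\nabla Q_j)\in S(\eta/\rho).
\end{equation}

We say that an expression in $(q,\phi)$ lies in $S(\omega)$ \emph{tamely} if it lies in $S(\omega)$ and, for every real $k$, its derivative in any direction $(q',\phi')\in\cQ^k\times S(\eta^{k+2})$ lies in $S(\eta^k\omega)$. This is required uniformly along segments of admissible pairs, and functions of $z$ are first composed with $\Phi$.

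Equation (\ref{eq:rest}) has the momentum law
\begin{equation} \label{eq:mom}
-\cP(u)\cdot\nabla u=\partial_tp(u)+\operatorname{div}\mathsf T(u),\qquad p(u)=-u_t\cdot\nabla u+\frac{2v}{3}\,u\cdot(u_x\wedge u_y).
\end{equation}
Here the cubic term is real, that is, it points in the $x$ direction. The tensor $\mathsf T_{kl}$ is $\partial_ku\cdot\partial_lu-\frac12\delta_{kl}|\nabla u|^2$, plus terms of the types $u_tu_t$ and $u\,u_t\nabla u$. Define
$$
\Sigma_j=\int\theta_j\,\cP(U)\cdot Q_j[\hat\zeta],\qquad \Pi_j=-\ell\int\theta_j\,\cP(U)\cdot\nabla U,\qquad P_j=\int\theta_j\,p(U).
$$
Let $Mb=4\pi b-8\pi v^2\re b$ for $b\in\C$. This map is invertible, and $\overline{Mb}=-4\pi v^2(b-\kappa\bar b)$.

\begin{lem} \label{lem:exp}
For admissible pairs the following hold tamely: $F\in S(\eta^2\rho^{-2})$, and
\begin{align}
\Sigma_j&=8\pi v^2\re\Big[\hat\zeta,\ \dot\zeta_j-\sum_{k\ne j}\frac{[\zeta_j,\zeta_k]\,\zeta_k}{(a_j-a_k)^2}\Big]+S(\eta^3), \label{eq:Sigma}\\
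P_j&=M\dot a_j-\tfrac{8\pi}{3}v+S(\eta^2), \label{eq:P}\\
\overline{\Pi_j}&=-4\pi v^2\ell\,\Big(\ddot a_j-\kappa\ddot{\bar a}_j-2\sum_{k\neq j}\frac{[\zeta_j,\zeta_k]^2}{(a_j-a_k)^3}\Big)+S(\eta^4). \label{eq:Pi}
\end{align}
Moreover, if $\cL^0=\partial_t^2-\Delta+\sum V_j^0$ and $\phi'\in S(\eta^m)$, then
\begin{equation} \label{eq:dF}
\partial_\phi F\,\phi'-\cL^0\phi'\in S(\eta^{m+1}\rho^{-2}).
\end{equation}
\end{lem}

\begin{proof}
The memberships $Q_j\in S(\ell/\rho_j)$, $\phi\circ\Phi^{-1}\in S(\eta^2)$, $\nabla\Phi\in S(1)$ and $\partial_t\Phi\in S(\eta)$ are tame. So are the remainder in (\ref{eq:D}) and the Taylor remainders of $Q_k$ at $a_j$. Every error below is built from these by products, derivatives and integrals, and the cancellations we use hold for all $q$. It is therefore enough to find the sizes.

Let $U_j=(1+v\re\dot a_j)Q_j$. The factor in front is chosen to cancel the term $-B_j(\dot a_j\cdot\nabla Q_j)$. What remains is
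\begin{equation} \label{eq:one}
\cP(U_j)=(\dot a_j\cdot\nabla)^2Q_j-(v\re\dot a_j)^2\Delta Q_j+B_jQ_j[\dot\zeta_j]+S\left(\eta^2\rho_j^{-2}(\eta+\rho_j/t)\right).
\end{equation}
Products of two different bubbles have weight $\ell^2\rho_j^{-2}\rho_k^{-2}\lesssim\eta^2\rho^{-2}$. The terms containing $\phi$ have weight $\eta^2\rho^{-2}$ too. This gives the bound on $F$. Relation (\ref{eq:dF}) follows from (\ref{eq:dU}), from $q-q^0\in\cQ^1$, and from $(\ell/\rho^2)(1/t+\eta/\rho)\lesssim\eta\rho^{-2}$.

On the support of $\theta_j$, expand the other bubbles at $a_j$ by (\ref{eq:D}). With $c_j=-\sum_{k\ne j}D(\zeta_k)(a_j-a_k)^{-2}$, we get
$$
\cP(U)=\cP(U_j)+V_j(2\re c_jz)+L_j(\phi\circ\Phi^{-1})+S\left(\eta^2/(d\rho)\right).
$$
Pair this with $\theta_jQ_j[\hat\zeta]\in S(\ell/\rho)$. The remainders here and in (\ref{eq:one}) contribute $S(\eta^3)$. So does $\phi$, because $L_j(\theta_jQ_j[\hat\zeta])\in S(\eta/d^2)$. In the explicit terms, removing $\theta_j$ costs $S(\eta^3)$. Now (\ref{eq:Sigma}) follows from Lemma~\ref{lem:static} and (\ref{eq:D}).

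On the same support, $U_t=-\dot a_j\cdot\nabla Q_j+S(\eta^2/\rho)$. Also $U-U_j$ is a function of $t$ in $S(\eta)$ plus an element of $S(\eta\rho/d)$. Since $\int\theta_j\,\partial_xQ_j\wedge\partial_yQ_j\in S(\eta^2)$, the formulas (\ref{eq:ints}) give (\ref{eq:P}).

By (\ref{eq:mom}),
$$
\Pi_j/\ell=\dot P_j-\int\left(\partial_t\theta_j\,p(U)+\nabla\theta_j\cdot\mathsf T(U)\right).
$$
On the support of $\nabla\theta_j$ we have $U=2\re h+S(\eta^2)$ and $U_t\in S(\eta^2/d)$, where $h=\sum_kD(\zeta_k)/(z-a_k)$. So, up to $S(\eta^3/d)$, the difference $\Pi_j/\ell-\dot P_j$ is the outward flux of the stress tensor of the harmonic function $2\re h$ through a circle around $a_j$. The complex conjugate of this flux is
$$
4\pi\operatorname{Res}_{a_j}(h'\cdot h')=-16\pi\sum_{k\ne j}\frac{D(\zeta_j)\cdot D(\zeta_k)}{(a_j-a_k)^3}=8\pi v^2\sum_{k\ne j}\frac{[\zeta_j,\zeta_k]^2}{(a_j-a_k)^3}.
$$
Together with (\ref{eq:P}), this proves (\ref{eq:Pi}).
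\end{proof}

\begin{lem} \label{lem:solve}
Let $m\in\R$ and $f\in S(\eta^m\rho^{-2})$. Suppose that the integrals of $\theta_jf$ against $\ell\nabla Q_j^0$ and $Q_j^0[\hat\zeta]$ lie in $S(\eta^{m+1})$. Then there is $\psi\in S(\eta^m)$ with $\cL^0\psi-f\in S(\eta^{m+1}\rho^{-2})$.
\end{lem}

\begin{proof}
Extend $f$ with the same bounds, so that it is supported in $|z|\le5t$. Subtracting bump functions of width $\ell$ and class $S(\eta^{m+1}\rho^{-2})$, we may assume that $\theta_jf$ is orthogonal to $\cK_j^0$. Proposition~\ref{prop:G}, transported to $Q_j^0$, solves $L_j^0\psi_j=\theta_jf$. Here $\psi_j\in S(\eta^m)$ and $\nabla\psi_j\in S(\eta^m/\rho_j)$. Let $\psi_0$ be the Newtonian potential solving $-\Delta\psi_0=(1-\sum\theta_j)f$. Then $\psi_0\in S(\eta^m)$ and $\nabla\psi_0\in S(\eta^m/(d+|z|))$. Hence $V_k^0\psi_j\in S(\eta^{m+1}\rho^{-2})$ whenever $k\ne j$.

With $\tilde\psi=\psi_0+\dots+\psi_4$, the only error left is
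$$
\tilde\psi_{tt}\in S\left(\eta^m(t^{-2}+\eta^2\rho^{-2})\right).
$$
Its part in $|z|\le Cd$ is acceptable. Its part in $|z|\ge Cd$, cut off to $|z|\le5t$, is removed by Proposition~\ref{prop:wave}. The resulting correction lies in $S(\eta^m)$, and its gradient lies in $S(\eta^m/t)$. So each $V_k^0$ maps it into $S(\eta^{m+2}\rho^{-2})$.
\end{proof}

We also need the linearization of (\ref{eq:ODE}) at $q^0$. In the variables $(a'/d,\dot a'/\eta,\zeta'/\sqrt\ell)\in\R^{32}$ and the time $\log t$, it is a periodic linear system. Floquet's theorem reduces it to constant coefficients, with two consequences. First, for a source in $S(\eta^k)$ it has a solution in $\cQ^k$, since resonances only produce powers of $\log t$. Second, it has a basis of solutions in classes $\cQ^{k_1},\dots,\cQ^{k_{32}}$ with the following property. If the $i$-th solution is divided by $\eta^{k_i}$, then the resulting matrix and its inverse are $\preceq1$.

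\begin{prop} \label{prop:approx}
There is an admissible pair for which $\cP(U)$ and all its derivatives vanish to infinite order as $t\to0$, uniformly in $|z|\le4t$.
\end{prop}

\begin{proof}
Suppose that an admissible pair satisfies, for some $m\ge2$,
\begin{equation} \label{eq:Hm}
F\in S(\eta^m\rho^{-2}),\qquad \Pi_j\in S(\eta^{m+1}).
\end{equation}
Then $\Sigma_j\in S(\eta^m)$. If $m\ge3$, choose $q'\in\cQ^{m-2}$ so that the linearizations at $q^0$ of the leading terms in (\ref{eq:Sigma}) and (\ref{eq:Pi}) equal $-\Sigma_j$ and $-\Pi_j$. Replace $q$ by $q+q'$. By tameness, and since $q-q^0\in\cQ^1$, we now have
\begin{equation} \label{eq:Hm2}
F\in S(\eta^m\rho^{-2}),\qquad \Sigma_j\in S(\eta^{m+1}),\qquad \Pi_j\in S(\eta^{m+2}).
\end{equation}
For $m=2$, the pair $(q^0,0)$ satisfies (\ref{eq:Hm2}) already, and this starts the induction.

By (\ref{eq:dU}), the integrals in Lemma~\ref{lem:solve} for $f=F$ differ from $-\Pi_j$ and $\Sigma_j$ by $S(\eta^{m+1})$. So that lemma provides $\psi\in S(\eta^m)$, and we replace $\phi$ by $\phi-\psi$. By (\ref{eq:dF}), the new $F$ lies in $S(\eta^{m+1}\rho^{-2})$. By tameness in (\ref{eq:Pi}), $\Pi_j$ changes by $S(\eta^{m+2})$. This is (\ref{eq:Hm}) with $m+1$ in place of $m$.

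Finally we sum the corrections as in Borel's lemma, cutting off the $m$-th one to a sufficiently short time interval.
\end{proof}

Fix this $U$, and let
$$
\cL w=w_{tt}-\Delta w+2(U_\xi\wedge w_y+w_\xi\wedge U_y).
$$
The same scheme lifts the Floquet solutions to approximate solutions of $\cL Z=0$. For $c\in\R^{32}$ we use the time dependent norm $|c|^2=\sum c_i^2\eta^{2k_i}$.

\begin{lem} \label{lem:Z}
There are functions $Z_c$, supported in $|z|\le4t$, and curves $q'=(a',\zeta')$, both linear in $c\in\R^{32}$, with the following properties. With $\alpha=|a'|/d$,
\begin{gather}
|c|\preceq\alpha+|\dot a'|/\eta+|\zeta'|/\sqrt\ell\preceq|c|,\qquad \|\cL Z_c\|\preceq|c|\,\eta^2/t, \label{eq:Z1}\\
Z_c=-\sum_ja_j'\cdot\nabla Q_j+S(|c|\,\ell/\rho),\qquad a'\in S(|c|\,d). \label{eq:Z2}
\end{gather}
On the support of $\theta_j$,
\begin{equation} \label{eq:Z3}
Z_c=-a_j'\cdot\nabla Q_j+Q_j[\zeta_j']+O(\alpha\ell/\rho+\eta|c|).
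\end{equation}
The derivative of $\int\theta_j\,p(u)$ at $U$ in the direction $Z_c$ is $M\dot a_j'+O(\eta^2|c|)$.
\end{lem}

\begin{proof}
Take the $i$-th Floquet solution as $q'$, and take $\phi'=0$. The derivatives of $F,\Sigma_j,\Pi_j$ in this direction satisfy (\ref{eq:Hm2}) with $m=k_i+2$. Apply the steps of the preceding proof to these derivatives; terms containing $F$ itself are negligible. We obtain $\phi'\in S(\eta^{k_i+2})$, and a correction of $q'$ in $\cQ^{k_i+1}$, for which the derivative of $F$ lies in $S(\eta^{k_i+4}\rho^{-2})$.

Let $Z_i$ be the derivative of $U$ in the direction $(q',\phi')$, cut off in $3t\le|z|\le4t$, where it lies in $S(\eta^{k_i+2})$. Put $Z_c=\sum c_iZ_i$. Then (\ref{eq:Z1}) holds, because $\|\eta^4\rho^{-2}\|\lesssim\eta^2/t$. The other statements follow by differentiating (\ref{eq:U}) and (\ref{eq:P}).
\end{proof}

\subsection{Linear estimates}

The coefficients of $\cL$ have size $1/\ell$, which is much larger than $1/t$. Nevertheless its solutions grow at most polynomially.

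\begin{prop} \label{prop:lin}
There are $K$ and $t_0>0$ such that, if $\psi$ is smooth, is supported in $|z|\le3t$ and vanishes near $t=0$, then
$$
\|\partial\psi(t)\|\le\int_0^ts^{-K}\|\cL\psi(s)\|\,ds\qquad\text{for } t\le t_0 .
$$
\end{prop}

The proof uses two pointwise identities. Let $\cT(f,g,h)=f\cdot(g_\xi\wedge h_y+h_\xi\wedge g_y)$. Then
\begin{equation} \label{eq:sym}
\cT(f,g,h)-\cT(g,f,h)=\partial_\xi\det(f,g,h_y)-\partial_y\det(f,g,h_\xi).
\end{equation}
For any vector field $Y=Y^0\partial_t+Y^1\partial_x+Y^2\partial_y$,
\begin{multline} \label{eq:Yid}
\cT(Yw,f,w)+Yf\cdot(w_\xi\wedge w_y)\\
=(Y^0-vY^1)\left[\partial_t\det(f,w_x,w_y)+\partial_x\det(f,w_y,w_t)+\partial_y\det(f,w_t,w_x)\right].
\end{multline}
Indeed, the left side is an alternating trilinear form evaluated on $(Y,\partial_\xi,\partial_y)$, and the bracket is its value on $(\partial_t,\partial_x,\partial_y)$. We also use Hardy's inequality with a logarithmic loss: $\|w/\rho\|\preceq\|\nabla w\|$ if $w$ is supported in $|z|\le5t$.

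\begin{proof}
\emph{Step 1: modulation.} Let $\mathsf p_j(w)$ be the derivative of $\int\theta_j\,p(u)$ at $U$ in the direction $w$. By (\ref{eq:dU}),
\begin{equation} \label{eq:pj}
\mathsf p_j(w)=-\int w_t\cdot\nabla Q_j-v\int\nabla w\cdot\nabla Q_j+O(\eta\|\partial w\|).
\end{equation}
Define also
$$
\mathsf s_j(w)=\int\theta_j(w_t+B_jw)\cdot Q_j[\hat\zeta],\qquad
\mathsf x_j(w)=\int\theta_j\left(w\cdot\nabla Q_j+v\,(w_t+B_jw)\cdot Q_j\right).
$$
As before, the terms with a factor $v$ in $\mathsf p_j$ and $\mathsf x_j$ point in the $x$ direction. Altogether we have $32$ real linear functionals of the Cauchy data $(w,w_t)$.

By (\ref{eq:Z2}), $\partial_tZ_c=O(\alpha\ell^2/\rho^3+|c|\eta\ell/\rho^2)$ on the support of $\theta_j$. So Lemmas~\ref{lem:static} and \ref{lem:Z}, with (\ref{eq:ints}), give
\begin{gather*}
\mathsf x_j(Z_c)=-Ma_j'+O(\ell|c|),\qquad \mathsf p_j(Z_c)=M\dot a_j'+O(\eta^2|c|),\\
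\mathsf s_j(Z_c)=8\pi v^2\re[\hat\zeta,\zeta_j']+O(\ell\alpha+\ell\eta|c|).
\end{gather*}
This system is triangular up to small errors. Therefore
\begin{equation} \label{eq:inv}
|c|\preceq\frac{|\mathsf x(Z_c)|}{d}+\frac{|\mathsf s(Z_c)|}{\ell}+\frac{|\mathsf p(Z_c)|}{\eta},\qquad \alpha\preceq\frac{|\mathsf x(Z_c)|}{d}+\eta|c| .
\end{equation}
Hence at each time there is a unique $c(t)$ such that all the functionals vanish on $w=\psi-Z_c$.

Here $w_t$ means $\psi_t-\partial_tZ_c$ with $c$ held fixed. Until Step 5, all time derivatives are taken with $c$ frozen at its current value, so that
\begin{equation} \label{eq:g}
\cL w=g,\qquad \|g\|\le\|\cL\psi\|+O(|c|\,\eta^2/t).
\end{equation}
On the support of $\theta_j$ this equation reads $w_{tt}+B_jw_t+L_jw=g+O(\eta|\partial w|/\rho)$. Using $L_jQ_j[\hat\zeta]=0$, $L_jQ_j=\Delta Q_j$ and (\ref{eq:pj}), we get
$$
\Big|\frac{d}{dt}\mathsf s_j(w)\Big|+\Big|\frac{d}{dt}\mathsf x_j(w)+\mathsf p_j(w)\Big|\preceq\eta\|\partial w\|+\ell\|g\| .
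$$
The linearization of (\ref{eq:mom}) gives $\frac{d}{dt}\mathsf p_j(w)\preceq\|\partial w\|/t+\|g\|$, because $\partial U=O(\eta/d)$ where $\nabla\theta_j\ne0$. Since the constraints hold at all times, these frozen derivatives equal the values of the functionals on $Z_{\dot c}$. Let $\alpha_{\dot c}$ be the quantity $\alpha$ attached to $Z_{\dot c}$. Then (\ref{eq:inv}) yields
\begin{equation} \label{eq:cdot}
\alpha_{\dot c}+\eta|\dot c|\preceq\|\partial w\|/t+\|g\| .
\end{equation}

\emph{Step 2: coercivity.} Write $w=\tilde w+\sum w_j$, where $w_j\in\cK_j$ and $\tilde w$ is orthogonal in $\dot H^1$ to every $\cK_j$. Put $N^2=\|w_t\|^2+\|\nabla\tilde w\|^2$ and $n=\sum\|\nabla w_j\|$.

The data $(\tilde w,w_t)$, and the $(w_k,0)$ with $k\ne j$, contribute $O(\ell N+\ell\eta n)$ to $\mathsf s_j$ and $\mathsf x_j$. Write $w_j=-b\cdot\nabla Q_j+Q_j[\chi]$. Up to $O(\ell\eta n)$, its contributions are $8\pi v^2\re[\hat\zeta,\chi]$ and $-Mb+O(\sqrt\ell\,|\chi|)$. So the constraints give $n\preceq N$. Let $\mathcal A$ be the union of the annuli that support the $\nabla\theta_j$. On $\mathcal A$, the $\nabla w_j$ have norm $O(\eta n)$. Thus
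\begin{equation} \label{eq:N}
\|\partial w\|\preceq N,\qquad \|\partial w\|_{L^2(\mathcal A)}\le CN .
\end{equation}

Let $H_j(w)=\frac12\|w_t\|^2+\frac12\langle L_jw,w\rangle$. Suppose for a moment that $w$ is orthogonal to $\cK_j$, and that
$$
\int w_t\cdot\partial_xQ_j+v\int\nabla w\cdot\nabla Q_j=0 .
$$
If $\sigma Q_j$ is the component of $w$ along $Q_j$, then $\|w_t\|^2\ge16\pi v^2\sigma^2$, by (\ref{eq:ints}). On the other hand $\langle L_jQ_j,Q_j\rangle=-8\pi$. Since $v^2>\frac12$, Proposition~\ref{prop:CM} shows that $H_j$ is coercive under these seven conditions.

Add to $2H_j$ a large multiple of the squares of the seven conditions, each normalized in the energy space. The result has the form $I+\mathsf K_j\ge c_0>0$, with $\mathsf K_j$ compact. The $\mathsf K_j$ are copies of one operator, at comparable scales, and the distance between their centers divided by the scale tends to infinity. Hence $\|\mathsf K_j\mathsf K_k\|\to0$ for $j\neq k$, and $I+\sum\mathsf K_j\ge c_0/2$ for small $t$. We apply this to $(\tilde w,w_t)$, which satisfies all the conditions up to $O(\eta N)$ by (\ref{eq:pj}). Restoring the $w_k$ changes the form by $O(\eta N^2)$, because $L_kw_k=0$ and $\|\,|Q_j|\nabla w_k\|\preceq\eta N$ for $j\ne k$. We conclude that
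\begin{equation} \label{eq:coer}
\int\frac12|\partial w|^2+2\sum_jQ_j\cdot(w_x\wedge w_y)\simeq N^2 .
\end{equation}

\emph{Step 3: energy.} Let $Y$ be the multiple of $\partial_t+\sum\theta_j\dot a_j\cdot\nabla$ for which $Y^0-vY^1=1$. Its coefficients differ from those of $\partial_t$ by $O(\eta)$. Their derivatives are at most $C/t$ on $\mathcal A$, and are $O(\eta/t)$ elsewhere. Put
$$
\cH=\int\frac{Y^0}{2}|\partial w|^2+w_t\cdot(Y^1w_x+Y^2w_y)+2U\cdot(w_x\wedge w_y).
$$
This differs from the left side of (\ref{eq:coer}) by $O(\eta N^2)$.

The size and orientation of a bubble change by a dilation and a rotation. That is,
$$
(\partial_t+\dot a_j\cdot\nabla)Q_j=\cG_jQ_j,\qquad \cG_j=\beta_j\Lambda_j+\Omega_j\wedge{},\qquad \Lambda_j=(z-a_j)\cdot\nabla,
$$
where $|\beta_j|+|\Omega_j|\le C/t$ and $|\dot\beta_j|+|\dot\Omega_j|\le C/t^2$. So $YU=\sum\cG_jQ_j+O(\eta/t)$. Multiplying (\ref{eq:g}) by $Yw$, and using (\ref{eq:Yid}) and (\ref{eq:N}), we find
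\begin{equation} \label{eq:Hdot}
\Big|\dot\cH-2\sum_j\int\cG_jQ_j\cdot(w_\xi\wedge w_y)\Big|\le\frac CtN^2+O(N\|g\|).
\end{equation}
The sum is $\preceq N^2/t$, but we cannot afford the loss hidden in $\preceq$. The next step removes it.

\emph{Step 4: virial correction.} Fix $j$, and drop it from $Q_j$, $\cG_j$, $\Lambda_j$, $\beta_j$ and $\Omega_j$. Let $\bar w(t)$ be a smoothly weighted mean of $w$ over the $j$-th annulus, and let $e=\theta_j(w-\bar w)$. By (\ref{eq:N}), (\ref{eq:g}) and Poincar\'e's inequality, $|\partial_t\bar w|\le CN/d$ and $|\partial_t^2\bar w|\le CN/d^2+C\|g\|/d$. It follows that $\|e_t\|+\|\nabla(e-w_j)\|\le CN$, and that
\begin{equation} \label{eq:e}
\|\cL e\|\le\frac{CN}{d}+C\|g\|,\qquad |H_j(e)|\le CN^2,\qquad \|e\|+\|\Lambda e\|\le CdN .
\end{equation}
For the last two bounds we used $L_jw_j=0$, $\|e\|\le\|\Lambda e\|$ and $\|\rho\nabla w_j\|_{L^2(|z|\le Cd)}\preceq\ell N$.

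We now multiply $\cL e$ by $(\cG+\beta/2)e$. By (\ref{eq:dU}), replacing $U$ by $Q$ in $\cL$ costs $O(\eta N^2/t)$. Let $\equiv$ denote equality up to such errors and up to total time derivatives. Integration by parts gives
$$
\int(e_{tt}-\Delta e)\cdot(\cG+\beta/2)e\equiv\frac\beta2\|\partial e\|^2 .
$$
From (\ref{eq:Yid}) with $Y=\Lambda$, from (\ref{eq:sym}), and from the rotation invariance of $\cT$, we get
\begin{align*}
\beta\int\cT(\Lambda e,Q,e)&\equiv-\beta\int\Lambda Q\cdot(e_\xi\wedge e_y)-\beta v\int Q\cdot(e_t\wedge e_y),\\
\frac\beta2\int\cT(e,Q,e)&\equiv\beta\int Q\cdot(e_\xi\wedge e_y),\\
\int\cT(\Omega\wedge e,Q,e)&\equiv-\int(\Omega\wedge Q)\cdot(e_\xi\wedge e_y).
\end{align*}
Adding twice these three to the previous identity, we obtain
\begin{equation} \label{eq:vir}
\int\cL e\cdot(\cG+\beta/2)e=\dot\cJ_j+\beta H_j(e)-2\int\cG Q\cdot(e_\xi\wedge e_y)+O(\eta N^2/t).
\end{equation}
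Here $\cJ_j$ collects the total derivatives. It is a sum of integrals of the types $e_t\Lambda e$, $e_te$, $(z-a_j)Q\nabla e\nabla e$ and $Qe\nabla e$, with coefficients at most $C/t$. So $\cJ=\sum\cJ_j$ is a quadratic form in $(w,w_t)$, and its polarization satisfies
\begin{equation} \label{eq:J}
\cJ(w,w')\preceq t^{-1}\|\partial w\|\,\|\rho\,\partial w'\|_{L^2(|z|\le Cd)}.
\end{equation}
In particular $\cJ=O(\eta N^2)$, and so $\cH-\cJ\simeq N^2$.

In the last integral of (\ref{eq:vir}), replacing $e$ by $w$ costs $O(\eta N^2/t)$. Combining (\ref{eq:Hdot}), (\ref{eq:e}) and (\ref{eq:vir}), we arrive at
\begin{equation} \label{eq:HJ}
\frac{d}{dt}(\cH-\cJ)\le\frac CtN^2+O(N\|g\|).
\end{equation}

\emph{Step 5: conclusion.} When $c$ is allowed to vary, the left side of (\ref{eq:HJ}) acquires the term $-(\cH-\cJ)(w,Z)$. Here $Z=Z_{\dot c}$, and $\cH(w,Z)$ is the derivative of $\cH$ at $w$ in the direction $Z$. Integrating by parts and using $Y^0\partial_\xi-\partial_x=v(Y-Y^2\partial_y)$, we find
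\begin{multline*}
\cH(w,Z)=\int w_t\cdot YZ-2v\,w\cdot(YZ\wedge U_y)\\
+\int w\cdot\left(Y^0\cL Z-YZ_t-2v\,YU\wedge Z_y\right)+O\Big(\frac1t\int_{\mathcal A}|w|\,|\partial Z|\Big).
\end{multline*}
Put $\sigma=\alpha_{\dot c}+\eta|\dot c|$. We have $YU=O(\eta^2/\rho)$, and (\ref{eq:Z2}) gives
$$
YZ=-\sum_j\dot a_j'\cdot\nabla Q_j+O(\eta\sigma/\rho),\qquad YZ_t=O(\eta\sigma/\rho^2),\qquad \partial Z=O(d\sigma/\rho^2).
$$
By (\ref{eq:pj}), the first integral is $\sum\dot a_j'\cdot\mathsf p_j(w)+O(\eta\sigma N)$, and $\mathsf p_j(w)=0$. The other terms are $O(\eta\sigma N)$, by Hardy's inequality and (\ref{eq:Z1}). So is $\cJ(w,Z)$, by (\ref{eq:J}). In view of (\ref{eq:cdot}), inequality (\ref{eq:HJ}) therefore holds for the true time derivative as well.

Let $\mathcal N^2=\cH-\cJ+\eta^3|c|^2$. By (\ref{eq:g}) and (\ref{eq:cdot}), the terms in $\frac{d}{dt}\mathcal N^2$ that couple $N$ and $c$ are $O(\eta^2|c|N/t)$. This is $O(\eta^{1/2}\mathcal N^2/t)$. Hence, for small $t$,
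$$
\frac{d}{dt}\mathcal N^2\le\frac Ct\mathcal N^2+\frac1t\,\mathcal N\,\|\cL\psi\| .
$$
Since $\|\partial\psi\|\preceq N+|c|/\eta\preceq\eta^{-5/2}\mathcal N$, Gronwall's inequality completes the proof.
\end{proof}

\subsection{Finite time blow up}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
First we correct $U$ to an exact solution. The commutator $[\cL,\nabla^k]$ has order at most $k$, and its coefficients are bounded by powers of $1/t$. So Proposition~\ref{prop:lin} and induction on $k$ give
$$
\|\partial\psi(t)\|_{H^k}\le\int_0^ts^{-K_k}\|\cL\psi(s)\|_{H^k}\,ds .
$$
By approximation, this defines $\cL^{-1}$ on sources that are supported in $|z|\le3t$ and make the right side finite. Let $\chi$ be a cutoff equal to $1$ on $|z|\le2$ and supported in $|z|\le3$. Consider the equation
$$
\psi=-\cL^{-1}\left(\chi(z/t)\,\cP(U)+2\psi_\xi\wedge\psi_y\right).
$$
For $k\ge2$, the right side is a contraction on the set where $\|\partial\psi\|_{H^k}\le t^{K_k+1}$, on a short time interval. This follows from Proposition~\ref{prop:approx}, since $H^k$ is an algebra. The fixed points for different $k$ agree for small $t$, and regularity persists. So $\psi$ is smooth, and vanishes to infinite order at $t=0$. Then $U+\psi$ solves (\ref{eq:rest}) in $|z|\le2t$.

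Let $\tilde u$ be obtained from $U+\psi$ by (\ref{eq:boost}). For some small $\delta>0$ it is a smooth solution of (\ref{eq:CMC}) in the region $|z|\le(1+2\delta)t$, $0<t\le T$. On $|z|\ge t$ it satisfies $|\partial^k\tilde u|\le C_kt^{\nu-k}$ for all $k\geq0$. Let $b_j,\lambda_j,R_j$ be the center, size and orientation of $Q_j$ at the moment when its center crosses the given time slice. By (\ref{eq:dU}), $\partial\tilde u$ differs from the sum in the theorem by $O(\eta/\rho)$. This tends to $0$ in $L^2$. Each term of the sum has squared norm $8\pi/\gamma$, and the terms are asymptotically orthogonal.

It remains to extend $\tilde u$ to the whole plane. Let $\tilde\chi$ be a cutoff equal to $1$ on $|z|\le1+\delta$ and supported in $|z|\le1+2\delta$. We look for a solution $u=\tilde\chi(z/t)\tilde u+r$, solving backwards in time with zero data for $r$ at $t=T$. The source in the equation for $r$ is supported in $(1+\delta)t\le|z|\le(1+2\delta)t$. By finite speed of propagation, $r$ vanishes for $|z|<(1+\delta)t$ and for $|z|>3T$. We may therefore cut off the coefficients of this equation to $|z|\ge t$.

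Given $0<|z_1|\le3T$, consider the domain of determinacy $|z-z_1|\le t+|z_1|/2$, $0\le t\le T$. In this domain the source vanishes for $t\geq2|z_1|/\delta$. For smaller $t$, the source and the coefficients are supported where $t\simeq|z_1|$. After rescaling by $|z_1|$, we thus have a problem on a bounded region, whose source and coefficients are at most $C_k|z_1|^\nu$ in every $C^k$. If $T$ is small, the standard energy method solves it smoothly down to $t=0$. By uniqueness these local solutions fit together, and $|\partial r|\le C|z|^{\nu-1}$.

Hence $\|\partial r(t)\|\le CT^\nu$, and $\partial r(t)$ converges in $L^2$ as $t\to0^+$ by dominated convergence. For $T$ small enough, $\|\partial u(t)\|^2\le33\pi/\gamma$ on $(0,T]$. Since Theorem~\ref{thm:ODE} provides arbitrarily small $\kappa$, the speed $v$ can be taken arbitrarily close to $1$.
\end{proof}

\end{document}
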